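# Riemannian metrics whose geodesics are circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Riemannian manifold of any dimension $n\ge2$ has local coordinates in which all geodesics are arcs of circles if and only if it is flat or locally isometric to a symmetric space of rank one. This answers a question of A. G. Khovanskii; the answer was known only for $n=2,3$. The same conclusion holds for immersions of any codimension into spheres and other quadrics that send geodesics to plane sections. The immersion need not be isometric or conformal. We also determine the form of all such maps.

## 1. Introduction

All manifolds and maps are smooth, and straight lines count as circles.

By Beltrami's theorem [Be], a metric whose geodesics are straight lines has constant curvature. Khovanskii asked for the analogous classification when the geodesics are circles. The higher-dimensional question is recorded among the open problems at the end of [Iz]. The best previous results are the following.

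* For $n=2$ the curvature is constant (Khovanskii [K1]). The same holds for a metric on a nondegenerate quadric surface whose geodesics are plane curves [K2].
* For $n=3$ the curvature is constant (Izadi [Iz]).
* For $n=4$ the Fubini–Study and complex hyperbolic metrics are further examples. Timorin [T2] proved that these and the flat metric are the only *Kähler* examples on domains of $\mathbb C^2$. Izadi notes that there are at least five geometries in this dimension.
* *Isometric* immersions into space forms that send geodesics to circles were classified by Hong, Little and Sakamoto [Ho, Li, Sa]. They are totally umbilical or come from Veronese embeddings.

### Results

Let $V$ be a finite-dimensional real vector space with a symmetric bilinear form $\langle\,,\rangle$, and let $Q\subset\mathbb P(V)$ be the quadric $\langle X,X\rangle=0$. For a map $f:M\to Q$ with local lift $F:M\to V\setminus\{0\}$, put
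$$h=\langle dF,dF\rangle .$$
Changing the lift multiplies $h$ by a positive function.

We call $f:(M,g)\to Q$ **circular** if $h$ is nondegenerate and $f$ maps every short geodesic arc into a projective plane. When $Q$ is a round sphere, this means that $f$ is an immersion taking geodesics to circles. Euclidean targets are included by stereographic projection.

**Theorem A.** *For a connected Riemannian manifold $(M,g)$ of dimension $n\ge2$, the following are equivalent.*

1. *Every point has a chart to $\mathbb R^n$ in which all geodesics are arcs of circles.*
2. *Every point has a neighbourhood with a circular map to some quadric.*
3. *Up to a constant factor in the metric, $M$ is locally isometric to one of*
$$\mathbb R^n,\quad S^n,\quad \mathbb RH^n,\quad \mathbb CP^m,\quad \mathbb CH^m,\quad \mathbb HP^m,\quad \mathbb HH^m,\quad \mathbb OP^2,\quad \mathbb OH^2 .$$

Thus circular geodesics force constant curvature in every odd dimension, and in dimension four there are exactly five geometries.

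The nondegeneracy of $h$ cannot be dropped. The geodesics of the plane metric $(1+|x|^{-1})|dx|^2$ are Kepler orbits, and $x\mapsto[1:x:|x|]$ sends them to plane sections of a quadric cone. This metric has nonconstant curvature.

To describe the maps, let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H,\mathbb O\}$. A *Hermitian polynomial* on $\mathbb K^m$ is a real linear combination of $1$ and the real components of the $x_i$ and the $x_i\bar x_j$.

**Theorem B.** *On the spaces of Theorem A, the circular maps are locally exactly the maps $[\Phi]$ with $\langle\Phi,\Phi\rangle=0$ and $\langle d\Phi,d\Phi\rangle$ nondegenerate, where $\Phi$ has the following form.*

1. *If the curvature is not constant: $\Phi$ is a $V$-valued Hermitian polynomial in the standard affine chart of $\mathbb KP^m$ or $\mathbb KH^m$.*
2. *If the curvature is constant: in coordinates that make the geodesics straight, either $\Phi$ is a polynomial of degree at most two, or $\Phi(x)=L(x)+u(x)O$. Here $L$ is affine, $u$ is a function and $O\in V$ is fixed.*

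The last case is central projection from $[O]$. Part 2 extends to all dimensions and codimensions the alternative between quadratic maps and central projections found in [T3] for analytic diffeomorphisms in dimension four; see also [T5] for maps of the plane. We do not list the polynomial solutions of $\langle\Phi,\Phi\rangle=0$. In arbitrary codimension that algebraic question contains the Hurwitz problem on sums of squares [T4].

**Theorem C.** *A pseudo-Riemannian manifold of any signature that has an immersion into a round sphere taking geodesics to circles is locally symmetric.*

### Method

We use the idea of Timorin's classification of maps taking lines to circles in dimension four [T3]. He writes the circle condition as a differential system with an auxiliary tensor, extracts two successive integrability conditions, and matches jets with explicit models.

His system relies on quaternions and a flat source. Ours is a linear third-order equation along geodesics, which we prolong using Jacobi fields. The first integrability condition makes $h$ a Killing tensor and relates it to the curvature $R$. The second is a linear algebraic equation involving $\nabla R$, and it forces $\nabla R=0$.

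### Conventions

We write $R_vw=R(w,v)v$, with the sign for which the Jacobi equation is $J''+R_vJ=0$. A prime is the covariant derivative along an affinely parametrized geodesic with velocity $v$. Thus
$$F'=dF(v),\qquad F''=\nabla^2F(v,v),\qquad F'''=\nabla^3F(v,v,v).$$

In Sections 2–4 we work locally. There $n\ge2$, the metric $g$ is pseudo-Riemannian, $f$ is circular, and **at least one of $g,h$ is definite**. Define $H$ by $h(x,y)=g(Hx,y)$. Each tangent space then has a basis $e_1,\dots,e_n$, orthogonal for both forms, with
$$He_i=\lambda_ie_i,\qquad \lambda_i\in\mathbb R\setminus\{0\}.$$

## 2. A linear equation of third order

Put $\sigma=\langle F'',F'\rangle=\frac12h(v,v)'$. Differentiating $\langle F,F\rangle=0$ gives
$$\langle dF,F\rangle=0,\qquad \langle\nabla^2F,F\rangle=-h,\qquad \langle F''',F\rangle=-3\sigma. \tag{1}$$

The next lemma is a form of the divisibility argument of [K1, T1, T4].

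**Lemma 1.** *There are smooth symmetric tensors $a,b,c$ of degrees $1,2,3$ such that along every geodesic*
$$F'''=a(v)F''+b(v,v)F'+c(v,v,v)F. \tag{2}$$
*Moreover, $a(v)h(v,v)=\frac32h(v,v)'$.*

*Proof.* The last assertion follows by pairing (2) with $F$. The form of (2) is preserved when $F$ is multiplied by a nowhere vanishing function. So we may assume that $\ell(F)=1$ for a linear functional $\ell$.

If $h(v,v)\neq0$, the Gram determinant of $F,F',F''$ is $-h(v,v)^3\ne0$. These vectors therefore span the three-dimensional subspace containing the lifted geodesic. Hence (2) holds for such $v$ with some scalar coefficients $a,b,c$. Applying $\ell$ gives $c=0$, and (1) gives $a=3\sigma/h(v,v)$.

Fix a point and regard $F',F'',F''',\sigma$ as polynomials in $v$. The operator $\pi(X)=h(v,v)X-\langle X,F'\rangle F'$ kills $F'$, so
$$h(v,v)\,\pi(F''')=3\sigma\,\pi(F'').$$
It follows that $h(v,v)$ divides $\sigma^2F'$. Since $dF$ is injective, $F'$ has two coprime linear components. Since $h$ has rank at least two, $h(v,v)$ is square-free. Thus $h(v,v)$ divides $\sigma$, and $a$ is linear in $v$.

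Now $bF'=F'''-aF''$ is polynomial, so the same coprimality shows that $b$ is a quadratic polynomial. The coefficients depend smoothly on the point by interpolation, and (2) extends to all $v$ by continuity. ∎

## 3. The first integrability condition

**Proposition 2.** *There are a local lift $F$ and a symmetric 2-tensor $\rho$ with the following properties. Put*
$$D_vw=R_vw-\rho(v,v)w+\rho(v,w)v,\qquad P(x;y,z)=(\nabla_x\rho)(y,z).$$
*Then $(\nabla_vh)(v,v)=0$, and for all $v,w$*
$$F'''+4\rho(v,v)F'+2\rho(v,v)'F=0, \tag{3}$$
$$h(v,D_vw)=0, \tag{4}$$
$$\begin{aligned}4\nabla^2F(v,D_vw)&+dF\big((\nabla_vR)(w,v)v-P(v;v,v)w\big)\\ &=\big(5P(w;v,v)-6P(v;v,w)\big)dF(v)+e(v,w)F.\end{aligned} \tag{5}$$
*Here $e$ is a scalar that vanishes if $P\equiv0$.*

*Proof.* Start with any lift. Along a geodesic write $A=dF$ and $R=R_v$. Let $a,b,c$ without arguments denote their values on $v$.

A variation through geodesics with Jacobi field $J$ varies $F$ by $y=AJ$. Using $J''=-RJ$, we get
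$$\begin{aligned}
y'&=A'J+AJ',\\
y''&=(A''-AR)J+2A'J',\\
y'''&=(A'''-3A'R-AR')J+(3A''-AR)J'.
\end{aligned}$$
The variation of (2) is
$$\begin{aligned}
y'''-ay''-by'-cy={}&\big((\nabla_Ja)(v)+a(J')\big)F''\\
&+\big((\nabla_Jb)(v,v)+2b(v,J')\big)F'\\
&+\big((\nabla_Jc)(v,v,v)+3c(v,v,J')\big)F.
\end{aligned}\tag{6}$$
At any point, $J$ and $J'$ can be prescribed independently. So for every parallel field $w$,
$$3A''w=(AR+2aA'+bA)w+a(w)F''+2b(v,w)F'+3c(v,v,w)F$$
and
$$\begin{aligned}
A'''w={}&(3A'R+AR'+aA''-aAR+bA'+cA)w\\
&+(\nabla_wa)(v)F''+(\nabla_wb)(v,v)F'+(\nabla_wc)(v,v,v)F .
\end{aligned}$$
Subtract the derivative of the first identity from three times the second:
$$\begin{aligned}
0={}&\big(8A'R+2AR'+aA''-3aAR+2(b-a')A'+(3c-b')A\big)w\\
&-a(w)F'''+\big(3(\nabla_wa)(v)-(\nabla_va)(w)-2b(v,w)\big)F''\\
&+\big(3(\nabla_wb)(v,v)-2(\nabla_vb)(v,w)-3c(v,v,w)\big)F'\\
&+3\big((\nabla_wc)(v,v,v)-(\nabla_vc)(v,v,w)\big)F .
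\end{aligned}\tag{7}$$

We pair (7) with $F$. By (1) and the formula for $A''w$,
$$\langle Ax,F\rangle=0,\qquad \langle A'x,F\rangle=-h(v,x),\qquad\langle F''',F\rangle=-a\,h(v,v),$$
$$3\langle A''w,F\rangle=-2a\,h(v,w)-a(w)h(v,v).$$
Define $\rho$ by $4\rho(v,v)=a'-b-\frac13a^2$. The result of the pairing is
$$h(v,R_vw)=\rho(v,v)h(v,w)-\big(\rho(v,w)-\tfrac14da(v,w)\big)h(v,v), \tag{8}$$
where $da(v,w)=(\nabla_va)(w)-(\nabla_wa)(v)$.

Take $v=e_i$ and $w=e_j$ with $i\neq j$. The left side of (8) is $\lambda_i\,g(e_i,R_{e_i}e_j)=0$. Therefore $\rho(e_i,e_j)=\frac14da(e_i,e_j)$. One side is symmetric and the other is skew, so $da=0$.

Write locally $a=3\,d\varphi$ and replace $F$ by $e^{-\varphi}F$. By the last assertion of Lemma 1, the new lift satisfies $h(v,v)'=0$ and $a=0$. We now apply the preceding formulas to this lift. Then $b=-4\rho$, and (8) becomes (4).

Since $\langle F'',F'\rangle=0$, we have
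$$\langle F'',F''\rangle=-\langle F''',F'\rangle=-b\,h(v,v).$$
Differentiate this and use $\langle F''',F''\rangle=-c\,h(v,v)$. We obtain $c=b'/2$, which proves (3). Polarizing gives
$$3c(v,v,w)=-2P(w;v,v)-4P(v;v,w).$$
Substituting these values of $a,b,c$ into (7) and dividing by two gives (5). ∎

From now on $F$ denotes this lift.

## 4. The second integrability condition

The cyclic sum of $\nabla h$ vanishes, by polarization of $(\nabla_vh)(v,v)=0$. Hence
$$2\langle\nabla^2F(v,x),dF(z)\rangle=(\nabla_vh)(x,z)+(\nabla_xh)(v,z)-(\nabla_zh)(v,x)=-2(\nabla_zh)(v,x).$$
Differentiating the tensor identity (4) in the direction $z$ now gives
$$\langle\nabla^2F(v,D_vw),dF(z)\rangle=-(\nabla_zh)(v,D_vw)=h\big(v,(\nabla_zD)_vw\big).$$
So pairing (5) with $dF(z)$ eliminates both $F$ and the derivatives of $h$. With
$$\Theta(x;y_1,y_2,y_3,y_4)=g\big((\nabla_xR)(y_1,y_2)y_3,\,y_4\big),$$
the result is
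$$\begin{aligned}
\Theta(v;w,v,v,Hz)&+4\Theta(z;w,v,v,Hv)\\
={}&P(v;v,v)h(w,z)+4P(z;v,v)h(v,w)-4P(z;v,w)h(v,v)\\
&+\big(5P(w;v,v)-6P(v;v,w)\big)h(v,z).
\end{aligned}\tag{9}$$

This is a linear equation for $(\Theta,P)$ in a single tangent space, and we solve it completely.

**Proposition 3.** *Equation (9) implies that $\Theta=0$ and that, for some covector $q$,*
$$P(x;y,z)=2q(x)h(y,z)+q(y)h(x,z)+q(z)h(x,y). \tag{10}$$

*Proof.* **Step 1: determination of $P$.** Write $P_{i;jk}=P(e_i;e_j,e_k)$. Direct substitution shows that the right side of (9) vanishes for every tensor of the form (10). Such a tensor has $P_{i;ii}=4q(e_i)h(e_i,e_i)$. Subtracting one from $P$, we may assume that $P_{i;ii}=0$ for all $i$. We must then show that $P=0$.

Put
$$\tau_{i;jk}=\frac{\Theta(e_i;e_j,e_i,e_i,e_k)}{h(e_i,e_i)},$$
which is symmetric in $j,k$. Taking $(v,w,z)=(e_i,e_j,e_k)$ in (9) gives
$$\lambda_k\tau_{i;jk}=-4P_{k;ij}\qquad(j,k\ne i). \tag{11}$$
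Taking $z=v$ in (9) gives
$$\Theta(v;w,v,v,Hv)=P(v;v,v)h(v,w)+\big(P(w;v,v)-2P(v;v,w)\big)h(v,v). \tag{12}$$

In (12) put $v=e_i+te_j$ and $w=e_k$, with $j,k\neq i$. On the left we may replace $Hv$ by $Hv-\lambda_iv=t(\lambda_j-\lambda_i)e_j$. The first term on the right is $O(t^2)$. The coefficients of $t^0$ and $t^1$ give
$$P_{k;ii}=2P_{i;ik},\qquad (\lambda_j-\lambda_i)\tau_{i;jk}=2(P_{k;ij}-P_{j;ik}-P_{i;jk}). \tag{13}$$

For $j=k\neq i$, equations (11) and (13) yield
$$(\lambda_j-\lambda_i)\tau_{i;jj}=-2P_{i;jj}=-4P_{j;ij}=\lambda_j\tau_{i;jj}.$$
Since $\lambda_i\ne0$, all these terms vanish.

Now let $i,j,k$ be distinct. By (11), $\tau_{i;jk}$ is also symmetric in $i,j$. It therefore has the same value $\tau$ for all orderings of the three indices. Substituting (11) into (13) gives
$$(\lambda_j+\lambda_k-3\lambda_i)\,\tau=0,$$
together with its permutations. If $\tau\ne0$, these equations force $\lambda_i=\lambda_j=\lambda_k=0$, which is impossible. Hence $P_{k;ij}=0$, and so $P=0$.

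**Step 2: an invariance of $\Theta$.** The right side of (9) is now zero. Consider the polynomial
$$\theta(v,w)=\Theta(v;w,v,v,w)$$
of bidegree $(3,2)$, and put
$$\alpha(u)=\Theta(v;w,v,v,u),\quad \xi(u)=\Theta(w;w,v,v,u),\quad \eta(u)=\Theta(v;w,v,w,u).$$
The second Bianchi identity gives
$$\Theta(u;w,v,v,w)=\xi(u)-\eta(u). \tag{14}$$
Let $u\cdot\partial_v$ denote differentiation in the variable $v$ in the direction $u$. By (14) and the curvature symmetries,
$$\begin{gathered}
(u\cdot\partial_v)\theta=\xi(u)-3\eta(u),\qquad (u\cdot\partial_w)\theta=2\alpha(u),\\
(w\cdot\partial_v)\alpha(u)=\xi(u)+\eta(u).
\end{gathered}\tag{15}$$

Equation (9) with $z=w$ says that $\alpha(Hw)=-4\xi(Hv)$. With $z=v$ it says that $\alpha(Hv)=0$. Applying $w\cdot\partial_v$ to the latter identity gives
$$\xi(Hv)+\eta(Hv)+\alpha(Hw)=0.$$
Thus $\eta(Hv)=3\xi(Hv)$, and (15) shows that
$$(Hv\cdot\partial_v)\theta=-8\xi(Hv)=(Hw\cdot\partial_w)\theta .$$
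In the coordinates of the basis $e_i$, this reads
$$Z\theta=0,\qquad Z=\sum_i\lambda_i\,(v_i\partial_{v_i}-w_i\partial_{w_i}).$$

**Step 3: vanishing of $\Theta$.** Put $X_k=\sum_i\lambda_i^k\,v_i\partial_{w_i}$. Since $\theta(v,w+tv)=\theta(v,w)$, we have $X_0\theta=0$. Since $[Z,X_k]=2X_{k+1}$, we get $X_k\theta=0$ for all $k\ge0$. By the Vandermonde determinant, $\theta$ is killed by
$$X^{(\lambda)}=\sum_{\lambda_i=\lambda}v_i\partial_{w_i}$$
for each eigenvalue $\lambda$ of $H$.

Grade polynomials by their degrees $p_\lambda$ in the variables $\{v_i:\lambda_i=\lambda\}$ and $r_\lambda$ in the variables $\{w_i:\lambda_i=\lambda\}$. The operators $Z$ and $X^{(\lambda)}$ are homogeneous for this grading, so they kill each homogeneous component of $\theta$.

Suppose that some component is nonzero. The operators $X^{(\lambda)}$ and $\sum_{\lambda_i=\lambda}w_i\partial_{v_i}$ generate a copy of $\mathfrak{sl}_2$. The component is a highest weight vector of weight $p_\lambda-r_\lambda$ in a finite-dimensional representation, so $p_\lambda-r_\lambda\ge0$. These nonnegative integers sum to $3-2=1$. Hence one of them, say for $\lambda=\mu$, equals $1$, and the others vanish. Then $Z$ multiplies the component by $\mu\ne0$, a contradiction.

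So $\theta=0$. Equations (15) now give $\alpha=0$, $\xi=3\eta$ and $\xi=-\eta$, whence $\xi=\eta=0$. By (14), the algebraic curvature tensor $\Theta(u;\cdot,\cdot,\cdot,\cdot)$ vanishes on all quadruples $(w,v,v,w)$. It is therefore zero. ∎

We have proved that $\nabla R=0$. For an immersion into a round sphere $h$ is definite, so **Theorem C** follows (the case $n=1$ is trivial).

## 5. Proof of Theorem A

From now on $g$ is Riemannian. The implication $1\Rightarrow2$ is stereographic projection.

### The implication $2\Rightarrow3$

We know that $\nabla R=0$. Let $\gamma(s)$ be a short unit-speed geodesic with $h(v,v)\ne0$. Choose independent solutions $\phi_0,\phi_1$ of
$$\phi''+\rho(v,v)\phi=0$$
with $\phi_0(0)\neq0$, and put $t=\phi_1/\phi_0$. Differentiation shows that $\phi_0^2,\ \phi_0\phi_1,\ \phi_1^2$ solve the scalar equation (3). So its solutions are the functions $\phi_0^2\,p(t)$, where $p$ is a polynomial of degree at most two.

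Put $E_\kappa(s)=\exp(2i\sqrt\kappa\,s)$ for real $\kappa\neq0$, and $E_0(s)=s$.

**Lemma 4.** *If $\kappa$ is an eigenvalue of $R_v$ on $v^\perp$, then $E_\kappa$ is a rational function of $t$, with complex coefficients, of degree one or two.*

*Proof.* By (3), the space $\Pi=\operatorname{span}(F,F',F'')$ is constant along $\gamma$. Let $w\perp v$ be a nonzero parallel field with $R_vw=\kappa w$.

We claim that $dF(w)\notin\Pi$. Suppose that $dF(w)=c_0F+c_1F'+c_2F''$. Pairing with $F$ gives $c_2=0$. Pairing with $dF$ then gives $h(w-c_1v,\cdot)=0$. So $w=c_1v$, which is false.

Choose a linear functional $\ell$ that vanishes on $\Pi$ and has $\ell(dF(w))\ne0$ at $s=0$. If $\psi''+\kappa\psi=0$, then $\psi w$ is a Jacobi field. By (6), the function $\psi\,\ell(dF(w))$ solves the scalar equation (3). By linearity this also holds for complex $\psi$.

Thus the ratio of two independent solutions $\psi$ is a ratio of polynomials of degree at most two in $t$. The function $E_\kappa$ is such a ratio, and it is not constant. ∎

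For $\kappa\ne0$ the functions $s$ and $E_\kappa(s)$ are algebraically independent, so they cannot both be rational in $t$. Consequently, if $h(v,v)\ne0$ and $R_v$ has a zero eigenvalue on $v^\perp$, then $R_v=0$.

Since $M$ is connected and $\nabla R=0$, it is locally isometric to a single simply connected symmetric space. If this space has rank at least two, every vector is tangent to a flat of dimension at least two [He, Ch. V]. Then $R_v=0$ for a dense set of $v$, and $M$ is flat. Otherwise the rank is one, and the classification of such spaces [He, Ch. X] gives statement 3.

### The models and the implication $3\Rightarrow1$

The flat case is trivial. Consider $\mathbb KP^m$ with $\varepsilon=1$, or $\mathbb KH^m$ with $\varepsilon=-1$. Here $m\ge2$, and $m=2$ if $\mathbb K=\mathbb O$. The case $\mathbb K=\mathbb R$ covers all nonzero constant curvatures.

The standard affine chart is $\{x\in\mathbb K^m:1+\varepsilon|x|^2>0\}$. Let $\mathcal E$ be the space of functions
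$$\frac{\Phi(x)}{1+\varepsilon|x|^2},\qquad \Phi\text{ a Hermitian polynomial}.$$
These are the linear functions on the usual model of the space by rank-one Hermitian matrices. We use the following standard facts; see [Bs, Ch. 3], [Ta] and [Mo, §19].

* **(M1)** The connected isometry group is transitive on unit tangent vectors and preserves $\mathcal E$. The map $x\mapsto-x$ is an isometry.
* **(M2)** The metric at $0$ is $|dx|^2$. The curve $(\tan s,0,\dots,0)$ for $\varepsilon=1$, or $(\tanh s,0,\dots,0)$ for $\varepsilon=-1$, is a unit-speed geodesic.
* **(M3)** For a unit vector $v$ at $0$, the operator $R_v$ equals $4\varepsilon$ on the orthogonal complement of $v$ in the $\mathbb K$-line through $v$. It equals $\varepsilon$ on the orthogonal complement of that line. In a coordinate plane $\mathbb K^2$, the $\mathbb K$-lines through $0$ are the axes and the graphs $\{(y,\zeta y)\}$ with $\zeta\in\mathbb K$.

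On the geodesic in (M2), each $u\in\mathcal E$ is a quadratic form in $\cos s,\sin s$, or in $\cosh s,\sinh s$. By (M1), it follows that
$$u'''+4\varepsilon u'=0\quad\text{along every unit-speed geodesic.} \tag{16}$$

The components of $(1,x,|x|^2)/(1+\varepsilon|x|^2)$ belong to $\mathcal E$. Along any geodesic this vector therefore stays in a subspace of dimension at most three. The map $x\mapsto[1:x:|x|^2]$ is inverse stereographic projection, so all geodesics are circles in the affine chart. By homogeneity every point has such a chart. This proves Theorem A. ∎

## 6. Proof of Theorem B

Each listed map sends geodesics into projective planes. This follows from (16) in part 1 and is immediate in part 2. Conversely, let $f$ be circular, with the lift $F$ of Proposition 2.

### Nonconstant curvature

We work near $0$ in one of the models above, with $\mathbb K\ne\mathbb R$. By (M1) this loses no generality.

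Both $\varepsilon$ and $4\varepsilon$ are eigenvalues of $R_v$ for unit $v$. By Lemma 4, both $E_\varepsilon$ and $E_\varepsilon^2$ have degree at most two in $t$. Hence $E_\varepsilon$ is a Möbius function of $t$. The Schwarzian derivatives of $E_\varepsilon$ and $t$ with respect to $s$ are $2\varepsilon$ and $2\rho(v,v)$, so these agree. By density, $\rho=\varepsilon g$.

It follows that $F$ satisfies (16) and that $P=0$. Equation (5) reduces to
$$\nabla^2F(v,D_vw)=0.$$
By (M3), $\nabla^2F(v,w)=0$ whenever $v,w$ are orthogonal vectors in the same $\mathbb K$-line at $0$. The Christoffel symbols vanish at $0$, because $x\mapsto-x$ is an isometry. So the quadratic Taylor term of $(1+\varepsilon|x|^2)F$ restricts to a multiple of $|x|^2$ on each $\mathbb K$-line.

Every quadratic form with this property is a Hermitian polynomial. To see this, restrict it to the axes and subtract a form $\sum c_i|x_i|^2$. What remains is $\sum_{i<j}B_{ij}(x_i,x_j)$ with $B_{ij}$ real bilinear. Restriction to the graphs in (M3) gives
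$$B_{ij}(y,\zeta y)=|y|^2B_{ij}(1,\zeta).$$
The identity $(\zeta y)\bar y=|y|^2\zeta$ holds in all four algebras. Therefore $B_{ij}(x_i,x_j)=B_{ij}(1,x_j\bar x_i)$, as required.

Thus the second-order Taylor polynomial $\Phi$ of $(1+\varepsilon|x|^2)F$ is Hermitian. The maps $F$ and $\Phi/(1+\varepsilon|x|^2)$ have the same 2-jet at $0$, and both satisfy (16). They agree along every geodesic from $0$, and hence near $0$.

### Constant curvature

Circularity depends only on unparametrized geodesics. We may therefore replace $g$ by the flat metric on a ball in $\mathbb R^n$, and take $F$ and $\rho$ for this metric.

Equation (4) becomes $\rho(v,v)h(v,w)=\rho(v,w)h(v,v)$. This says that $\rho(v,v)/h(v,v)$ has zero differential in $v$. So $\rho=kh$ for a smooth function $k$. This function plays the role of the invariant $C$ of [T3].

Setting $x=y=z$ in (10) and using $(\nabla_vh)(v,v)=0$ gives $dk=4q$. Taking the $h$-trace of (10) in $y,z$ then gives
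$$k\operatorname{tr}_h(\nabla_xh)=\tfrac{1-n}{2}\,dk(x).$$
Along any path this is a homogeneous linear differential equation for $k$. So $k$ vanishes either identically or nowhere.

If $k\equiv0$, then (3) says that $F'''=0$ along every line. Thus $F$ is a polynomial of degree at most two.

Suppose that $k$ vanishes nowhere. If $h(v,w)=0$ and $h(v,v)\ne0$, then $D_vw=-k\,h(v,v)w$. Equations (5) and (10) give
$$k\,\nabla^2F(v,w)+q(v)\,dF(w)+q(w)\,dF(v)\in\mathbb RF.$$
For $G=|k|^{1/4}F$, this says that $\nabla^2G(v,w)\in\mathbb RG$. A bilinear form that vanishes on all such pairs $v,w$ is a multiple of $h$. Hence
$$\nabla^2G=h\otimes W+S\otimes G$$
for a smooth $V$-valued function $W$ and a symmetric tensor $S$. By (1), $\langle W,G\rangle\ne0$. So $G,W,\partial_1G,\dots,\partial_nG$ are linearly independent.

Since lines go to plane curves, $\partial_v^3G\in\operatorname{span}(G,\partial_vG,W)$ whenever $h(v,v)\neq0$. It follows that $\partial_vW$ lies in the same span. By linearity in $v$, there is a function $\mu$ with
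$$\partial_vW\equiv\mu\,\partial_vG \pmod{G,W}.$$
Replace $W$ by $W-\mu G$ and $S$ by $S+\mu h$. Then $\partial_vW\equiv\beta(v)G$ modulo $W$, for a 1-form $\beta$. For constant vectors $x,y,z$ we obtain
$$\partial_x\partial_y\partial_zG\equiv S(y,z)\,\partial_xG+\big(\beta(x)h(y,z)+(\partial_xS)(y,z)\big)G\pmod W .$$

The left side is symmetric in $x,y$. Since $n\ge2$, this gives first $S=0$ and then $\beta=0$. So the line $\mathbb RW$ is constant, say $\mathbb RO$, and $\nabla^2G$ takes values in it. Therefore $G(x)=L(x)+u(x)O$ with $L$ affine. ∎
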